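\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{corA}[theoA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\bF}{\mathbf F}
\newcommand{\bV}{\mathbf V}
\newcommand{\bI}{\mathbf I}
\newcommand{\bx}{\mathbf x}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sM}{\mathsf M}
\newcommand{\brho}{\overline\rho}
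\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}

\title[A $p$-adic Tunnell--Saito theorem]{A $p$-adic Tunnell--Saito theorem for $\GL_2$ over a $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any extension of $\QQ_p$ of degree $d$, with $p\ge5$, and let $L/F$ be quadratic. We study the restriction to $L^\times$ of the mod $p$ and $p$-adic representations of $\PGL_2(F)$ and of its inner form that occur in completed cohomology. Under two hypotheses on the residual Galois representation, the toric periods of the two groups together form a module over the Clifford algebra of a local Galois cohomology group. The locally algebraic periods are the ones killed by the Bloch--Kato subspace. We deduce that the toric multiplicity is generically $2^{2d-1}$ times the classical one. When the deformation problem is unobstructed this holds at every point, including mod $p$, and it determines both derived Hom-complexes.
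\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Toric periods with complex and with $p$-adic coefficients}

Let $F$ be an extension of $\QQ_p$ of degree $d$, let $L/F$ be a quadratic field extension, and let $D$ be the quaternion division algebra over $F$. The compact torus $\Gamma=L^\times/F^\times$ lies in both $\PGL_2(F)$ and $D^\times/F^\times$. Let $\pi$ be an infinite-dimensional irreducible smooth complex representation of $\PGL_2(F)$, and let $\pi^D$ be its Jacquet--Langlands transfer, which may be zero. Tunnell \cite{Tun} and Saito \cite{Sai} proved that for every smooth character $\eta$ of $\Gamma$,
\begin{equation}\label{eq:TS}
\dim\Hom_\Gamma(\eta,\pi)+\dim\Hom_\Gamma(\eta,\pi^D)=1 .
\end{equation}
The first term is the nonzero one exactly when $\varepsilon(\frac12,\pi\times\Ind\eta)=\omega_{L/F}(-1)$.

Harris asked what becomes of this theorem in the $p$-adic Langlands program. For $\GL_2(\QQ_p)$, Morra \cite{Mor} and Dospinescu \cite{Dos} showed that the naive spaces of periods vanish. Chen and Wang \cite{CW} then computed the derived Hom-complexes. For the representations of $\GL_2(\QQ_p)$ attached to Galois representations, they found the multiplicity $2$ at every nonexceptional character. For $F\neq\QQ_p$ their method reaches only principal and special series.

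Less is known for the other representations when $F\ne\QQ_p$. Wang and Yang \cite{WY} proved that supersingular representations have no toric quotients. Building on work of Sorgdrager \cite{Sor}, Zhao \cite{Zha} proved admissibility of the restriction to a ramified torus under a Casimir condition, and Dotto, Le, Le Hung and Morra \cite{DLLM} deduced finite length. These results give no value for the multiplicity and no substitute for the $\varepsilon$-dichotomy.

We supply both, for every $F$, every $L$ and both inner forms. The periods for the two groups are the two \emph{half-spin representations} attached to a quadratic space $H^1(L,V)$ of dimension $4d$. The multiplicity $2$ of \cite{CW} is thus the first term of the sequence $2^{2d-1}$. The dichotomy in \eqref{eq:TS} reflects the fact that the pure spinor of the Bloch--Kato Lagrangian lies in only one of the two halves.

\subsection{The main theorems}\label{ss:main}

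Let $p\geq5$. Let $\bF$ be a totally real field with a place $v$ such that $\bF_v=F$. Let $B$ be a totally definite quaternion algebra over $\bF$. Let $B'$ be obtained from $B$ by changing the invariants at $v$ and at one real place, and assume $B'\ne M_2(\QQ)$. The groups
\[
G=B_v^\times/F^\times,\qquad G'=B_v'^\times/F^\times
\]
are $\PGL_2(F)$ and $D^\times/F^\times$, in either order.

Fix a level $U^v=\prod_{w\ne v}U_w$ for $B^\times/\bF^\times$, one of whose factors is torsion-free. For a level $U_v$ at $v$, let $Y_{U_v}$ be the Shimura set of $B^\times/\bF^\times$ and $X_{U_v}$ the Shimura curve of $B'^\times/\bF^\times$. Fix a non-Eisenstein maximal ideal $\fm$ of the spherical Hecke algebra, and put
\[
M=\varprojlim_{U_v}H_0(Y_{U_v},\ZZ_p)_\fm,\qquad
\mathcal N=\varprojlim_{U_v}H_1(X_{U_v,\overline\bF},\ZZ_p)_\fm .
\]
Let $T$ be the completed Hecke algebra acting faithfully on $M\oplus\mathcal N$, and let $\FF=T/\fm$. There is a representation $\rho:\Gal_\bF\to\GL_2(T)$ with cyclotomic determinant, and $\mathcal N=\rho\otimes_TM'$ for a $T[G']$-module $M'$ \cite[\S5]{Sch}. Let $\chi:\Gal_L\to\Gamma$ be the reciprocity map. Throughout the paper we assume:
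\begin{itemize}
\item[(H1)] the image of $\brho$ contains $\SL_2(\FF)$;
\item[(H2)] $H^0(L,\brho\otimes(\overline\eta\circ\chi))=0$ for every character $\overline\eta:\Gamma\to\overline\FF{}^\times$.
\end{itemize}
Condition (H2) holds, for instance, if $\mu_p\not\subset L$ and $\brho|_{\Gal_F}$ has no subcharacter of order at most $2$.

\subsubsection{The Clifford structure}
Put
\[
A=T[[\Gamma]],\qquad \bV=\rho|_{\Gal_L}\otimes\chi,\qquad H=H^1(L,\bV).
\]
The $A$-module $H$ is free of rank $4d$. Tate duality gives it a perfect symmetric form $\langle\ ,\ \rangle$, and we set $q(a)=\frac12\langle a,a\rangle$.

\begin{theoA}\label{A}
The $A$-modules $M$ and $M'$ are finitely generated, and $M\oplus M'$ is a $\ZZ/2$-graded module over the Clifford algebra of $H$. That is, there are $A$-linear operators $c(a)$ exchanging $M$ and $M'$, depending $A$-linearly on $a\in H$, such that $c(a)^2=q(a)$.
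\end{theoA}

Let $E$ be a finite extension of $\QQ_p$ or of $\FF$. A \emph{point} is a pair $y=(x,\eta)$ of continuous homomorphisms $x:T\to E$ and $\eta:\Gamma\to E^\times$. Let $\Pi_x$ and $\Pi'_x$ be the $x$-eigenspaces in the continuous $E$-duals of $M$ and $M'$. They are admissible Banach, or smooth mod $p$, representations of $G$ and $G'$. Put
\[
P_y=\Hom_\Gamma(\eta,\Pi_x),\qquad P'_y=\Hom_\Gamma(\eta,\Pi'_x),\qquad V_y=\rho_x|_{\Gal_L}\otimes(\eta^{-1}\circ\chi).
\]
By Theorem \ref{A}, $P_y\oplus P'_y$ is a Clifford module for $H_y=H^1(L,V_y)$.

\subsubsection{The dichotomy}

\begin{definition}
A point $y$ in characteristic $0$ is \emph{balanced} if the following hold: $\rho_x|_{\Gal_F}$ and $\eta\circ\chi$ are de Rham; $D_{\rm cris}(V_y)^{\varphi=1}=0$; and for each embedding of $L$, one Hodge--Tate weight of $V_y$ is $\le0$ and the other is $\geq1$.
\end{definition}

\begin{theoA}\label{B}
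Let $y$ be balanced. A vector of $P'_y$ is locally algebraic if and only if it is killed by the Lagrangian $H^1_f(L,V_y)\subset H_y$.
\end{theoA}

Call $x$ \emph{classical} if $\Pi'_x$ has nonzero locally algebraic vectors. These then form $m(x)$ copies of one irreducible representation, where $m(x)$ is the dimension of the $U^v$-invariants in the prime-to-$v$ part of the automorphic representation. For such $x$, Theorem \ref{B} shows that the sign in \eqref{eq:TS} decides whether the pure spinor of $H^1_f$ occurs in $P'_y$.

\subsubsection{Multiplicities and homological branching}

\begin{definition}\label{def:patch}
A \emph{smooth patching} of $M$ consists of the following data:
\begin{itemize}
\item a map $S_\infty=W(\FF)[[z_1,\dots,z_k]]\to R_\infty$ of complete regular local rings with residue field $\FF$, such that $\dim R_\infty=\dim S_\infty+2d$;
\item a compact $R_\infty[G]$-module $M_\infty$ that is finite free over $S_\infty[[K]]$ for small open $K\subset G$;
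\item an isomorphism $M_\infty/(z)\simeq M$ compatible with a surjection $R_\infty\to T$.
\end{itemize}
A smooth patching of $M'$ is defined in the same way.
\end{definition}

This is what the Taylor--Wiles--Kisin method produces when the local deformation rings are formally smooth; see \cite{GN} and \cite[\S8]{BHHMS}. At $v$ the condition is $H^2(F,\mathrm{ad}^0\brho)=0$.

\begin{theoA}\label{C}
\begin{itemize}
\item[(i)] Each irreducible component of $\Spec A[1/p]$ has a dense open subset $\mathcal U$ and an integer $m\geq1$ with the following property. For $y\in\mathcal U$, after extending scalars, $P_y$ is the sum of $m$ copies of one half-spin representation of $H_y$, and $P'_y$ is the sum of $m$ copies of the other. The points $y\in\mathcal U$ at which $P'_y$ contains a nonzero smooth vector are Zariski dense, and $m=m(x)$ at all of them.
\item[(ii)] Suppose that $\Gamma$ has no $p$-torsion and that $M$ or $M'$ has a smooth patching. Then $m=m(x)$ is the same for all classical $x$, and $M$ and $M'$ are free over $A$ of rank $2^{2d-1}m$. The description of $P_y$ and $P'_y$ in {\rm(i)} holds at every point, in characteristic $0$ and in characteristic $p$.
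\end{itemize}
\end{theoA}

\begin{corA}\label{D}
Under the hypotheses of Theorem \ref{C}{\rm(ii)}, put $r=2^{2d-1}m$. Let $(x,\eta)$ be any point, and let $\Pi$ be $\Pi_x$ or $\Pi'_x$. Then $\Pi|_\Gamma\simeq\mathcal C(\Gamma,E)^{\oplus r}$ and
\[
\RHom_\Gamma(\eta,\Pi)\simeq E^{\oplus r}[0],\qquad \RHom_\Gamma(\Pi,\eta)\simeq E^{\oplus r}[-d].
\]
Here $\RHom$ is computed in smooth representations if $E$ has characteristic $p$, and in admissible Banach representations otherwise. The same holds for the representations cut out of $M_\infty$ by the points of $R_\infty$.
\end{corA}

\begin{remark}
\begin{itemize}
\item[(i)] No condition is placed on the ramification of $F$, and $\brho|_{\Gal_F}$ may be irreducible. For $d=m=1$, Corollary \ref{D} agrees with the nonsplit case of \cite{CW}. For ramified $L$ it gives the rank $4^dm$ over the Iwasawa algebra of the pro-$p$ part of $\Gamma$. Up to an index, this is the rank that bounds the length in \cite{DLLM}. For unramified $F$ and generic $\brho$, much finer information on $\Pi$ is available in \cite{BHHMS,BHHMS2}.
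\item[(ii)] We treat only the trivial central character and nonsplit tori, and we do not claim that $\Pi_x$ depends only on $\rho_x|_{\Gal_F}$.
\item[(iii)] The shape of the answer has a precedent in the geometric Langlands program. There Lysenko \cite{Lys} found half-spin representations in Waldspurger periods, and Liu and Wang \cite{LW} studied Clifford actions on periods. For symplectic Galois representations of rank two, Burungale, Kobayashi, Nakamura and Ota \cite{BKNO} related Bloch--Kato Lagrangians to $\varepsilon$-factors. Theorem \ref{B} is close in spirit to Pan's classicality theorem \cite{Pan}. None of these results is used below.
\end{itemize}
\end{remark}

\subsection{Outline of the proofs}

Finiteness over $A$ comes from the infinitesimal character, as in \cite{Sor,Zha}. For unramified $L$ we have to compare two different radii of analyticity, which we do by a convexity argument.

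The $v$-adic uniformization of the curve contains a copy of the Shimura set, made of points with local complex multiplication by $L$. Their Abel--Jacobi classes define $c(a):M\to M'$, much as in Howard's construction of big Heegner points \cite{How}. The key observation is that, at a prime of the kind used by Kolyvagin \cite{Kol}, a Heegner class and its derivative behave like the two basis vectors of a half-spin representation in rank four. Global reciprocity carries this structure to $v$, one plane of $H$ at a time. It also shows that $c(a)$ is onto for suitable $a$. Injectivity follows from level raising and Mazur's principle \cite{Rib}.

For Theorem \ref{B}, we show that the kernel of a power of a root vector is contained in the kernel of a Clifford operator. The Clifford relations then force equality. Theorem \ref{C} follows by comparison with \eqref{eq:TS}.

\subsection{Organization of the paper}

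Section \ref{s:prel} collects preliminaries, and \S\ref{s:adm} proves finiteness. The Heegner classes are studied in \S\ref{s:heeg}. Theorems \ref{A}, \ref{B} and \ref{C} are proved in \S\ref{s:cliff}, \S\ref{s:alg} and \S\ref{s:mult}.

\subsection{Notation}

We fix $\overline\bF\subset\overline F$. Uniformizers correspond to arithmetic Frobenius elements, and the cyclotomic character has Hodge--Tate weight $1$. The set $S$ consists of the places above $p$ and those where $B$ or $U^v$ ramifies. For $w\notin S$, $T_w$ is the Hecke operator and $q_w$ is the size of the residue field. For $\tau:L\to E$, we write $\bar\tau$ for the other embedding with the same restriction to $F$, and $\alpha_\tau(\gamma)=\tau(\gamma)/\bar\tau(\gamma)$.

We fix a basis $(U_n)$ of small uniform subgroups of $G'$ normalized by $\Gamma$. We put $X_n=X_{U_n}$, $\Gamma_n=\Gamma\cap U_n$, $X=\varprojlim X_n$ and $Y=\varprojlim Y_{U_v}$. The extension $L_n/L$ is the one with group $\Gamma/\Gamma_n$.

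\section{Preliminaries}\label{s:prel}

\subsection{Completed homology}\label{ss:compl}

We use the following standard facts. The modules $M$ and $M'$ are finite free over $\ZZ_p[[K]]$ for every small open pro-$p$ subgroup $K$, and homology at finite level is recovered by taking coinvariants. Hence smooth vectors are dense in their duals, and locally algebraic vectors are dense in the locally analytic ones.

The locally algebraic vectors are sums of $A$-eigenvectors, and they come from Hilbert modular forms. If the algebraic type is $\bigotimes_{\sigma:F\to E}\mathrm{Sym}^{2k_\sigma}$, then $\rho_x$ is de Rham at $v$ with $\sigma$-weights $-k_\sigma$ and $k_\sigma+1$. Its Weil--Deligne representation is that of the local component $\pi_v$ \cite{Ski,Liu}. Since $\pi_v$ is unitary and generic, its Rankin--Selberg $L$-factor with a unitary character of $L^\times$ has no pole at $\frac12$. So $D_{\rm cris}(V_y)^{\varphi=1}=0$ for every locally algebraic $\eta$. In particular, $y$ is balanced whenever $P_y$ or $P'_y$ contains a nonzero locally algebraic vector.

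\subsection{The quadratic module}\label{ss:quad}

The extension $\bigcup L_n$ of $F$ has group $\Gamma\rtimes\langle j\rangle$, where $j$ has order $2$ and inverts $\Gamma$. By Shapiro's lemma $H=H^1(F,\bI)$, where
\[
\bI=\rho\otimes\ZZ_p[[\Gamma\rtimes\langle j\rangle]] .
\]
Here $\Gal_F$ acts on the second factor from the left, and $\Gamma\subset A$ acts from the right. The symmetric form $(a+jb,a'+jb')\mapsto ab'+a'b$ and the determinant form on $\rho$ give a perfect alternating pairing $\bI\times\bI\to A(1)$. Cup product then defines $\langle\ ,\ \rangle$.

Right multiplication by $j$ gives an involution $a\mapsto a^*$ of $H$. It is semilinear for the involution $\iota$ of $A$ that inverts $\Gamma$, and $\langle a^*,b^*\rangle=\iota\langle a,b\rangle$. Let $H^\pm$ be its eigenspaces.

\begin{lemma}\label{l:basis}
The module $H$ is free of rank $4d$, its form is perfect, and $H^1(L,\bV\otimes_AQ)=H\otimes_AQ$ for finitely generated $Q$. It has an orthogonal basis consisting of $2d$ vectors of $H^+$ and $2d$ vectors of $H^-$.
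\end{lemma}

\begin{proof}
By (H2) and duality, $H^0$ and $H^2$ vanish at each maximal ideal of $A$. The first sentence follows from the Euler characteristic formula and Tate duality.

By Gram--Schmidt, which respects the signs, it suffices to find the basis modulo the radical of $A$. Suppose $\iota$ fixes a residue field pointwise. Then $\Ind\overline\eta$ is a sum of two characters, so $H^+$ and $H^-$ reduce to orthogonal subspaces of dimension $2d$. On the remaining factors there is a unit $\delta$ with $\iota\delta=-\delta$. There we take an orthogonal basis inside $H^+$ and multiply half of it by $\delta$.
\end{proof}

\subsection{Clifford modules}

\begin{lemma}\label{l:crit}
Let $c:H\to\Hom_A(M,M')$ be $A$-linear. Suppose that, for both signs and every $u\in H^\pm$ with $q(u)\in A^\times$, the map $c(u)$ is bijective and
\begin{equation}\label{eq:rel}
\bigl(c(u)^{-1}c(u')\bigr)^2=-q(u')/q(u)\qquad\text{for all }u'\in H^\mp\text{ orthogonal to }u .
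\end{equation}
Then $c$ extends to an action of the Clifford algebra on $M\oplus M'$.
\end{lemma}

\begin{proof}
Let $(u_i)$ be the basis of Lemma \ref{l:basis}, and let $u_i$ act on $M'$ by $q(u_i)c(u_i)^{-1}$. Then $u_i$ and $u_k$ anticommute if and only if \eqref{eq:rel} holds for the pair $(u_i,u_k)$. This is the case if their signs differ.

If the signs agree, choose a basis vector $u$ of the other sign and put $g_i=c(u)^{-1}c(u_i)$. Applying \eqref{eq:rel} to $u'=u_i,\ u_k,\ u_i+u_k$ gives $g_ig_k=-g_kg_i$. Hence $(g_i^{-1}g_k)^2=-q(u_k)/q(u_i)$, as required.
\end{proof}

If $H$ is split, its Clifford algebra is $\mathrm{End}(S^+\oplus S^-)$, where the half-spin modules $S^\pm$ have rank $2^{2d-1}$. By Morita theory, every graded module has the form
\begin{equation}\label{eq:morita}
M=(S^+\otimes W_0)\oplus(S^-\otimes W_1),\qquad M'=(S^-\otimes W_0)\oplus(S^+\otimes W_1).
\end{equation}
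We need two classical facts over a field.
\begin{itemize}
\item[(S1)] The kernel of a nonzero vector on $S^+$, or on $S^-$, has at most half the dimension of that space.
\item[(S2)] The vectors of $S^+\oplus S^-$ killed by a Lagrangian form a line, which lies in $S^+$ or in $S^-$.
\end{itemize}

\section{Admissibility of the restriction to the torus}\label{s:adm}

\begin{theorem}\label{t:fin}
The modules $M$ and $M'$ are finitely generated over $A$. In characteristic $0$, all vectors of $P_y$ and $P'_y$ are locally analytic.
\end{theorem}

Let $E/\QQ_p$ be large, with integers $\cO$, uniformizer $\varpi$ and residue field $k_E$. Let $\sM$ be $M$ or $M'$, with scalars extended from $W(\FF)$ to $\cO$.

\subsection{Coordinates and normal forms}

Write the Lie algebra of the group as $\mathfrak l\oplus Lj$, where $\mathfrak l$ is the Lie algebra of $\Gamma$ and $j$ is a quaternion conjugating $L$. Let $e_L$ and $f_L$ be the ramification index and residue degree of $L/\QQ_p$. Let $\varpi_L$ be a uniformizer of $L$, and let $(\omega_a)$ be a $\ZZ_p$-basis of the integers of its maximal unramified subfield. Fix a basis $(\zeta_i)$ of $\mathfrak l$. For integers $\nu\gg N\geq p$ put
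\[
x_{i,a}=\exp(p^\nu\varpi_L^i\omega_aj)-1\quad(0\le i<e_L),\qquad b_i=\exp(p^\nu\zeta_i)-1 .
\]
These are coordinates on $\cO[[K]]$ for a uniform group $K$. Give $b_i$ the weight $N$, and give $x_{i,a}$ a rational weight $w_i$ close to $p^{i/e_L}$. For $\nu\gg N$, the weights define a $p$-valuation on $K$ with abelian graded Lie algebra.

Let $t_1,\dots,t_k$ generate $\fm$, and put $\Lambda=\cO[[K]][[t_1,\dots,t_k]]$. For small $\theta,s>0$, let $v_s$ be the Gauss valuation for which $v_s(p)=1$ and
\[
v_s(t^\alpha b^\beta x^\gamma)=\theta|\alpha|+s\cdot\mathrm{weight}(b^\beta x^\gamma).
\]
It satisfies $v_s(fg)\ge v_s(f)+v_s(g)$, and monomials commute up to terms of larger valuation \cite[\S4]{ST}.

Write $\sM=\Lambda^n/I$. For $f\in\Lambda^n$, look at the terms of $f\bmod\varpi$ of least degree in $t$, and let $\mathrm{in}(f)\in k_E[t,b,x]^n$ be the sum of those of least weight. Let $\gr\sM$ be the quotient of $k_E[t,b,x]^n$ by the submodule spanned by the $\mathrm{in}(f)$ with $f\in I$. Choose a set $\fB$ of monomials forming a basis of $\gr\sM$.

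\begin{lemma}\label{l:nf}
We have $\sM=\prod_{\beta\in\fB}\cO\beta$. Define $v_s$ on $\sM$ as the Gauss valuation in this basis. For every small $\theta$ there is $s_0>0$ such that, for $s\le s_0$,
\[
v_s(fu)\geq v_s(f)+v_s(u)\qquad(f\in\Lambda,\ u\in\sM).
\]
Equality holds for $f=Z^k$ and $u=\beta\in\fB$, if $Z$ is a linear form in the $x_{i,a}$ for one $i$ and $Z^k\beta\ne0$ in $\gr\sM$.
\end{lemma}

\begin{proof}
Choose $f_1,\dots,f_h\in I$ whose initial forms generate the submodule of all initial forms. Take $\theta$ small, and then $s_0$ small. Then for every $s\le s_0$, each $f_i$ is a lift of $\mathrm{in}(f_i)$ plus terms of larger valuation.

Dividing in $k_E[t,b,x]^n$ and lifting, we write each monomial as $\mu=\sum a_if_i+r+\mu'$. Here $r$ is a combination of elements of $\fB$ of the same degree and weight as $\mu$, and $v_s(\mu')>v_s(\mu)$ for all $s\le s_0$. The values of $v_s$ form a discrete set, so iteration converges. It gives a linear map $\Lambda^n\to\prod\cO\beta$ that is the identity modulo $I$ and does not decrease any $v_s$.

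Thus $\prod\cO\beta\to\sM$ is onto. It is injective modulo $\varpi$ by the choice of $\fB$, hence injective because $\sM$ is $\cO$-flat. The two remaining assertions follow from the construction.
\end{proof}

Let $\sM_s$ be the completion of $\sM[1/p]$ for $v_s$. Let $\sM^{\rm an}=D(K,E)\otimes_{\cO[[K]]}\sM$ be the dual of the space of locally analytic vectors. It maps continuously to $\sM_s$.

Each $t_i$ acts on $\sM$ by a matrix over $\cO[[K]]$ that is nilpotent modulo the maximal ideal. So $\sM^{\rm an}$ is a module over $\cO(\mathfrak Y)$, where $\mathfrak Y$ is the rigid generic fibre of $\mathrm{Spf}\,A$.

For $\sigma:F\to E$, normalize the Casimir element $\Omega_\sigma$ so that it acts on $\mathrm{Sym}^{2k}$ by $k(k+1)$. Then $\Omega_\sigma$ acts on $\sM^{\rm an}$ by minus the determinant of the $\sigma$-Sen operator of $\rho$. Indeed, by \S\ref{ss:compl} this holds on the dense subspace of locally algebraic vectors; compare \cite{DPS}. This determinant is a power series in $t$ converging on the open polydisc. Hence, for fixed $\theta$, the operator $\Omega_\sigma$ on $\sM_s$ is bounded independently of $s$.

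\subsection{Root vectors}

Below, $O(1)$ denotes quantities bounded independently of $N$, $\nu$ and $s$. Let $(\omega_a^*)$ be the basis dual to $(\omega_a)$ for the trace. A root vector for the character $\alpha_\tau$ is
\[
e_\tau=\sum_{i,a}\tau(\delta_i\omega_a^*)\log(1+x_{i,a}),
\]
where $(\delta_i)$ is proportional to the dual basis of $(\varpi_L^i)$ and is scaled so that $\delta_i$ has valuation $-i/e_L$. For $\varsigma:k_L\to k_E$ put $Z_{i,\varsigma}=\sum_a[\varsigma(\omega_a^*)]x_{i,a}$. Modulo $\varpi$, these forms have the same span as the $x_{i,a}$. Fix one of them and call it $Z$.

\begin{lemma}\label{l:root}
For $s$ small the following hold.
\begin{itemize}
\item[(i)] $v_s(e_\tau)=\log_ps+O(1)$.
\item[(ii)] $v_s([e_\tau,Z^k])\ge k\,v_s(Z)+v_s(e_\tau)+\nu-O(1)$ for all $k$.
\item[(iii)] Call $s$ \emph{$\tau$-good} if $e_\tau$ is a scalar times a power of $Z$, plus terms of larger valuation. The $\tau$-good $s$ contain a geometric progression of ratio $p^{-f_L}$.
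\item[(iv)] $v_s(e_\tau e_{\bar\tau}u)\geq v_s(u)+2\log_p(Ns)-O(1)$ for $u\in\sM_s$.
\end{itemize}
\end{lemma}

\begin{proof}
The dominant terms of $e_\tau$ are among those in $x_{i,a}^{p^m}$, which have valuation $-(m+i/e_L)+sp^mw_i$. This gives (i).

The points $(m+i/e_L,\ p^mw_i)$ are the vertices of a strictly convex polygon. So each pair $(i,m)$ is the only dominant one for some $s$, and then $(i,m+1)$ is the only dominant one for $s/p$. If $\varsigma^{p^m}$ is the reduction of $\tau$, the dominant part is a multiple of $Z_{i,\varsigma}^{p^m}$. This gives (iii).

For $g\in K$ we have $[e_\tau,g]=(e_\tau-\mathrm{Ad}(g)e_\tau)g$, and $\mathrm{Ad}(g)\equiv1$ modulo $p^{\nu-O(1)}$. The Leibniz rule now gives (ii).

Finally, let $\sigma=\tau|_F$. Up to a fixed scalar, $e_\tau e_{\bar\tau}=p^{2\nu}\Omega_\sigma-h^2+p^\nu h$, where $h$ is a combination of the $\log(1+b_i)$ with fixed coefficients. We have $v_s(h)\ge\log_p(Ns)-O(1)$, and $\Omega_\sigma$ stays bounded as $s\to0$. This gives (iv).
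\end{proof}

\begin{proposition}\label{p:nilp}
For $N$ large and $\nu\gg N$, the module $\gr\sM$ is finite over $k_E[t,b]$.
\end{proposition}

\begin{proof}
We show that each $Z$ is nilpotent on $\gr\sM$. Otherwise there is $\beta\in\fB$ with $Z^k\beta\ne0$ for all $k$. For $u\in\sM_s$ put
\[
\mu_s(u)=\lim_{k\to\infty}\bigl(v_s(Z^ku)-k\,v_s(Z)\bigr)\in[v_s(u),\infty].
\]
The sequence is nondecreasing, and $\mu_s(\beta)=v_s(\beta)$ by Lemma \ref{l:nf}. Write $Z^ke_\tau u=e_\tau Z^ku-[e_\tau,Z^k]u$ and apply Lemma \ref{l:root}(ii) and (iii). We obtain
\begin{equation}\label{eq:mu}
\mu_s(e_\tau u)=v_s(e_\tau)+\mu_s(u)\quad\text{if $s$ is $\tau$-good and }\mu_s(u)-v_s(u)<\nu-O(1).
\end{equation}

Take $u=e_{\bar\tau}\beta$ and $\psi(s)=\mu_s(u)-v_s(\beta)$. The expansion of $Z^ku$ in the basis $\fB$ does not depend on $s$. So $v_s(Z^ku)$ is an infimum of affine functions of $s$, and $\psi$ is concave. Moreover $\psi(s)\geq\log_ps-O(1)$.

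Choose a small $\bar\tau$-good $s_1$, and a $\tau$-good $s_2\in[s_1,p^{f_L}s_1]$. By \eqref{eq:mu}, $\psi(s_1)=\log_ps_1+O(1)$. Concavity at the three points $s_1/2<s_1\le s_2$ gives $\psi(s_2)\le\log_ps_2+O(1)$. Hence $\mu_{s_2}(u)-v_{s_2}(u)=O(1)$, and \eqref{eq:mu} applies to $u$ at $s_2$. It gives
\[
v_{s_2}(e_\tau e_{\bar\tau}\beta)\le\mu_{s_2}(e_\tau u)\le v_{s_2}(\beta)+2\log_ps_2+O(1).
\]
For $N$ large this contradicts Lemma \ref{l:root}(iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fin}]
By Proposition \ref{p:nilp}, the exponents of $x$ in $\fB$ are bounded. By Lemma \ref{l:nf}, $\sM$ is therefore finite over $\cO[[t,b]]$.

A vector $\phi$ of $P_y$ or $P'_y$ is a functional on $\sM$ on which the $t_i$ and $b_i$ act by scalars of valuation at least some $\delta>0$. If $\theta\le\delta$ and $sN\le\delta$, then $\phi$ is continuous for $v_s$. So it extends to $\sM^{\rm an}$.
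\end{proof}

\section{Heegner classes}\label{s:heeg}

\subsection{The local construction}

Put $\cJ_n=H_1(X_{n,\overline\bF},\ZZ_p)_\fm$. By (H1), some $t_0=T_w^2-(q_w+1)^2$ is a unit of $T$. This operator kills $H_0(X_{n,\overline\bF})$. For a point $\bx\in X_n(k)$, let $\kappa(\bx)\in H^1(k,\cJ_n)$ be $t_0^{-1}$ times the Kummer class of the divisor $t_0\bx$.

Let a CM point of $X$ be \emph{of type $L$} if $g\bx=\bx\chi(g)$ for all $g\in\Gal_L$. By Shimura reciprocity, a CM point $[z,(g_w)_w]$ with CM field $\cK$ is of type $L$, up to a Galois conjugation reversing the orientation, exactly when $g_v^{-1}\cK_vg_v=L$.

\begin{proposition}\label{p:unif}
For a suitable embedding $\Gamma\subset G$, there is a continuous injection $i:Y\to X(\overline F)$ with the following properties. It commutes with $\Gamma$ and with the Hecke correspondences away from $v$. Its values satisfy $g\,i(\mathbf y)=i(\mathbf y)\chi(g)$ for $g\in\Gal_L$. Its image contains all CM points of type $L$, and these are dense in $Y$.
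\end{proposition}

\begin{proof}
We recall the uniformization of the basic locus at $v$. It is due to \v Cerednik and Drinfeld if $B'_v$ is a division algebra (see \cite{BZ}), and to Carayol otherwise \cite{Car1,Car2}. Let $\mathcal M$ be the set of $\mathbb C_p$-points of the Drinfeld, respectively Lubin--Tate, tower at infinite level, modulo $F^\times$. It has commuting actions of $G$, $G'$ and the Weil group. There is an equivariant injection
\[
B^\times\backslash\bigl(\mathcal M\times(B\otimes\mathbb A_f^v)^\times/(\mathbb A_{\bF,f}^{v})^\times U^v\bigr)\longrightarrow X(\mathbb C_p),
\]
induced by open immersions of rigid spaces at finite level. A CM point with $\cK_v\simeq L$ is the image of a pair $[\xi,g^v]$ in which $\xi$ has complex multiplication by $L$. Such $\xi$ form a single orbit under $G\times G'$, and each stabilizer is a diagonally embedded copy of $\Gamma$; see \cite[\S3]{Wei}.

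Choose $\xi$ coming from a CM point of type $L$. Its stabilizer defines the embedding $\Gamma\subset G$, and the Weil group of $L$ acts on $\xi$ through $\chi$. Put $i([g_v,g^v])=[g_v\xi,g^v]$.

Any CM point of type $L$ is $[g_v\xi g',g^v]$ for some $g'\in G'$ that centralizes $\Gamma$. Then $g'\in\Gamma$, so the point lies in the image of $i$. The points $i([1,g^v])$ are Hecke translates of a CM point of type $L$, and the $[1,g^v]$ are dense in $Y$ by weak approximation.
\end{proof}

Let $\fa\subset A$ be an open ideal. Put $\overline M=M/\fa M$ and $\overline M'=M'/\fa M'$, which are finite by Theorem \ref{t:fin}. For $n$ large, $W=\rho\otimes_T\overline M'$ is a quotient of $\cJ_n$.

Twist the action of $\Gal_L$ on $W$ by $\chi$, so that $W=\bV\otimes_A\overline M'$. For $\mathbf y\in Y$, the class $\kappa(i(\mathbf y))\in H^1(L_n,W)$ is then invariant under $\Gamma/\Gamma_n$. By (H2), $H^0(L_n,W)$ has no invariants under this abelian group, so it has no cohomology. The class therefore descends uniquely to $H^1(L,W)=H\otimes_A\overline M'$.

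This class is locally constant in $\mathbf y$. Passing to the limit over $\fa$ gives an $A$-linear map
\[
c:M\longrightarrow H\otimes_AM' .
\]
For $a\in H$, we define $c(a):M\to M'$ by pairing with $a$.

\subsection{Global classes}

Keep $\fa$ and $n$. Choose an open ideal $J\subset T$, and increase $n$, so that $\fa$ contains $J$ and $\Gamma_n-1$. Let $\bx$ be a CM point of type $L$ with CM field $\cK$. Let $k\supset\cK$ be the field of definition of its image in $X_n$, and let $C=\Gal(k/\cK)$. Then $\Gal(k/\bF)=C\rtimes\langle j\rangle$, and the decomposition group at $v$ is $(\Gamma/\Gamma_n)\rtimes\langle j\rangle$.

The ring $R=(T/J)[C]$ is free over $(T/J)[\Gamma/\Gamma_n]$. A subscript $R$ denotes extension of scalars. Put $V_R=(\rho/J)\otimes R$, with $\Gal_\cK$ acting on both factors, and
\[
\bI_R=\Ind_\cK^\bF V_R=\Ind_k^\bF(\rho/J).
\]
As in \S\ref{ss:quad}, each $H_w=H^1(\bF_w,\bI_R)$ has a symmetric $R$-bilinear form and an involution $*$. The involution also acts on $H^1(\bF,\bI_R)$, and $H_v=H\otimes_AR$.

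Regard CM points of type $L$ as points of $Y$, and put
\[
\theta_0=\sum_{t\in C/\Gamma}[t\bx]\otimes t\in\overline M_R,\qquad
\kappa_0=\sum_{t\in C/\Gamma}\kappa(t\bx)\otimes t .
\]
The class $\kappa_0$ is $C$-invariant. By (H1) it descends uniquely to $H^1(\bF,\bI_R\otimes_R\overline M'_R)$. Its localization at $v$ is $c(\theta_0)$, since this is true over $L_n$. As $\bx$ varies, the coefficients of the elements $\theta_0$ span $\overline M$, by Proposition \ref{p:unif}.

Let $S'\supset S$ be a finite set containing the places where $k$ or $\bx$ ramifies, and let $c_\infty$ be a complex conjugation.

\begin{lemma}\label{l:cheb}
Let $a_w\in H_w$ be given for $w\in S'$. There are infinitely many primes $\ell$, inert in $\cK$ and with $T_\ell,\ q_\ell+1\in J$, for which some $\tilde a\in H^1(\bF,\bI_R)$ is unramified outside $S'\cup\{\ell\}$ and localizes to $a_w$ at every $w\in S'$.
\end{lemma}

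\begin{proof}
We first show that $\ZZ_p[\Gal_k]\to M_2(T/J)$ is onto. Since $\SL_2(\FF)$ is perfect, it lies in $\brho(\Gal_k)$. Lifting matrix units, we see that the image is $M_2(T_1)$ for a subring $T_1$ with residue field $\FF$. Each $\rho(g)$ with $g\in\Gal_\bF$ normalizes this algebra, so it equals $\lambda u$ with $u\in\GL_2(T_1)$ and $\lambda$ a scalar. Taking determinants gives $\lambda^2\in T_1$, hence $\lambda\in T_1$ by Hensel's lemma. As $T$ is generated by traces, $T_1=T/J$.

We now work over $k$, by Shapiro's lemma. Let $\mathcal S$ be the group of classes in $H^1(k,(\rho/J)^\vee(1))$ unramified outside $S'$, and let $k_1=k(\rho/J)$. Since $-1\in\rho(\Gal_k)$, restriction to $k_1$ is injective on $\mathcal S$. The image of the evaluation map
\[
\Gal_{k_1}\longrightarrow\Hom_{T/J}\bigl(\mathcal S,(\rho/J)^\vee(1)\bigr)
\]
is an $M_2(T/J)$-submodule on which no nonzero class vanishes. So this map is onto.

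Choose $e$ such that $e$ and $c_\infty e$ form a basis of $\rho/J$. There is then $h\in\Gal_{k_1}$ such that, for all $z\in\mathcal S$,
\[
\langle e,z(h)\rangle=-\sum_{w\in S'}\langle a_w,z\rangle_w,\qquad\langle c_\infty e,z(h)\rangle=0 .
\]
Let $\lambda$ be a prime of $k$, above a prime $\ell$ of $\bF$, whose Frobenius over $\bF$ is $c_\infty h$ on the field cut out by $\mathcal S$. Then $\ell$ has the stated properties, and $\Frob_\lambda=(c_\infty h)^2$. It follows that $\langle e,z(\Frob_\lambda)\rangle=\langle e,z(h)\rangle$. So the $a_w$, together with the singular class at $\lambda$ given by $e$, pair to zero with $\mathcal S$. Poitou--Tate duality now provides $\tilde a$.
\end{proof}

\begin{proposition}\label{p:rec}
For all but finitely many $\ell$ as in Lemma \ref{l:cheb}, there exist:
\begin{itemize}
\item an element $\theta_1\in\overline M_R$, and a global class $\kappa_1$ with localization $c(\theta_1)$ at $v$;
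\item an $R$-linear map $\theta':V_R\to\overline M'_R$;
\item an $R$-linear map $\Psi:H_\ell\to\Hom_R(R^2,V_R)$ such that $\det\Psi$ is a unit times $q$.
\end{itemize}
They satisfy, for every $\tilde a\in H^1(\bF,\bI_R)$ unramified outside $S'\cup\{\ell\}$,
\begin{equation}\label{eq:rec}
c(\tilde a_v)\theta_i+\sum_{w\in S'\setminus\{v\}}\langle\tilde a_w,\kappa_i\rangle_w=\theta'\bigl(\Psi(\tilde a_\ell)\epsilon_i\bigr)\qquad(i=0,1),
\end{equation}
where $\epsilon_0,\epsilon_1$ is the standard basis of $R^2$.
\end{proposition}

\begin{proof}
We recall the Euler system relations \cite{Nek}. We have $T_\ell\bx=\sum_{i=0}^{q_\ell}\sigma^i\bx'$, where $\bx'$ is a CM point of type $L$. It is defined over a cyclic extension $k'/k$ of degree $q_\ell+1$, with generator $\sigma$. This extension is totally ramified above $\ell$ and split above $v$. Above $\ell$, the point $\bx'$ reduces to the Frobenius transform of $\bx$.

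Put $\mathcal D=\sum i\sigma^i$, so that $(\sigma-1)\mathcal D=q_\ell+1-\sum\sigma^i$. The image of $\kappa(\mathcal D\bx')$ in $H^1(k',W)$ is $\sigma$-invariant, so it descends to a class $\kappa'(\bx)\in H^1(k,W)$. Define $\theta_1$ and $\kappa_1$ as we defined $\theta_0$ and $\kappa_0$, using $\mathcal D\bx'$ and $\kappa'(\bx)$.

We compute at a prime above $\ell$. Lift $\sigma$ to the inertia group. Let $\Phi$ be the Frobenius of $\bF_\ell$ acting on $\cJ_n$, and let $\phi\in\Gal_{k'}$ be a Frobenius element, which acts as $\Phi^2$. Let $f_0$, $f'$ and $f$ be cocycles with values in $\cJ_n$ for $\kappa(\bx)$, $\kappa(\bx')$ and $\kappa(\mathcal D\bx')$. They are unramified. Put $z=f_0(\phi)$. The congruence gives $f'(\phi)=\Phi z+(\Phi^2-1)u'$ for some $u'$. We can also write
\[
\sigma f-f=(q_\ell+1)f'-T_\ell f_0+\partial u\qquad(u\in\cJ_n).
\]
The value of $\kappa'(\bx)$ at $\sigma$ is the image of $u$ in $W$. Evaluate at $\phi$, where the left side vanishes, and use $T_\ell=\Phi+q_\ell\Phi^{-1}$. Since $\Phi^2-1$ is injective on $\cJ_n$, we get $u=-q_\ell\Phi^{-1}z-(q_\ell+1)u'$. This equals $\Phi z$ in $W$. The value of $\kappa'(\bx)$ at $\phi$ is a multiple of $\sum i=q_\ell(q_\ell+1)/2$, hence zero.

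The group $\Gal_{\cK_\ell}$ acts trivially on $V_R$. So a local class $a$ is a pair $(a(\phi),a(\sigma))$. We have shown that, for some $z\in V_R\otimes_R\overline M'_R$,
\[
(\kappa_0)_\ell=(z,0),\qquad(\kappa_1)_\ell=(0,\Phi z).
\]
Let $[\ ,\ ]$ be the determinant form on $V_R$. Conjugation by the Frobenius of $\bF_\ell$ fixes $\phi$ and inverts $\sigma$. So the local pairing is
\[
\langle a,b\rangle_\ell=\varepsilon\bigl([a(\phi),\Phi b(\sigma)]+[a(\sigma),\Phi b(\phi)]\bigr)
\]
for a unit $\varepsilon\in R$. On $V_R$ we have $\Phi^2=1$ and $\det\Phi=-1$. Put
\[
\Psi(a)\epsilon_0=-\Phi a(\sigma),\qquad\Psi(a)\epsilon_1=a(\phi),\qquad\theta'(t)=-\varepsilon[t,z].
\]
Then $\langle a,\kappa_i\rangle_\ell=-\theta'(\Psi(a)\epsilon_i)$ and $\det\Psi(a)=\varepsilon^{-1}q(a)$. Equation \eqref{eq:rec} is now the global reciprocity law for $\tilde a\cup\kappa_i$.
\end{proof}

\subsection{Nonvanishing}

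\begin{lemma}\label{l:nonzero}
Let $Q$ be a nonzero quotient of $\overline M'$. There is a CM point $\bx$ of type $L$ such that $\kappa(\bx)\ne0$ in $H^1(k,\rho\otimes Q)$.
\end{lemma}

\begin{proof}
The classes $\kappa(\bx)$ are the fibres of a $(\rho\otimes Q)$-torsor $\mathcal T\to X_n$. Its geometric monodromy is the given map $H_1(X_n)\to\rho\otimes Q$.

Fix $1\ne\gamma\in\Gamma_n$. The $U_n$-conjugates of nontrivial elements of $\Gamma_n$ form an open set, which therefore contains $\gamma U_{n'}$ for some $n'$. By strong approximation, $X_{n'}\to X_n$ is geometrically connected over each component. Also, $H_1(X_{n'})\to\rho\otimes Q$ is onto. So on some component, the geometric monodromy group of $\mathcal T\times_{X_n}X_{n'}$ contains an element $(w,\gamma)$ with $w\neq0$.

Choose a number field over which $\rho\otimes Q$ is constant, this component is defined, and arithmetic and geometric monodromy agree. Let $\mathfrak q$ be a large prime of $\bF$ that splits completely in it. By Chebotarev's theorem for curves, the reduction of $X_n$ at $\mathfrak q$ has a rational point with Frobenius in the class of $(w,\gamma)$.

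The correspondence $T_{\mathfrak q}$ reduces to the sum of the graph of Frobenius and its transpose \cite{Car1}. Both meet the diagonal transversally at our point. By Weierstrass preparation, the point lifts to a fixed point of $T_{\mathfrak q}$ over an extension of $\bF_{\mathfrak q}$ of degree at most $2$. Such a fixed point is a CM point.

After adjoining its CM field $\cK$, the Frobenius is replaced by a power $(w,\gamma)^{2^i}$. Since $p$ is odd, the class $\kappa$ of this point is nonzero. Moreover, the Frobenius acts on a suitable lift $[z,(g_w)_w]\in X$ by a nontrivial element of $\Gamma$. By Shimura reciprocity that element comes from $g_v^{-1}\cK_v^\times g_v$, so $g_v^{-1}\cK_vg_v=L$. This point, or a Galois conjugate of it, is of type $L$.
\end{proof}

\section{The Clifford relations}\label{s:cliff}

Fix $u\in H^\pm$ with $q(u)\in A^\times$. Let $u'=(u'_w)_{w\in S'}$ be a family of local classes of the opposite sign. View $u$ as a family supported at $v$, and apply Lemma \ref{l:cheb} to $u+u'$. The two eigencomponents of $\tilde a$ under $*$ are global classes $\tilde u$ and $\tilde u'$ with localizations $u$ and $u'$.

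By reciprocity $q(\tilde u_\ell)=-q(u)$, so $\Psi(\tilde u_\ell)$ is invertible. Let $\theta:R^2\to\overline M_R$ send $\epsilon_i$ to $\theta_i$. Then \eqref{eq:rec} gives
\begin{equation}\label{eq:inv}
\theta'=c(u)\,\theta\,\Psi(\tilde u_\ell)^{-1}.
\end{equation}

\subsection{Surjectivity}

\begin{proposition}\label{p:surj}
The map $c(u):M\to M'$ is onto.
\end{proposition}

\begin{proof}
It suffices to prove this modulo $\fa$. Let $I(u)\subset\overline M'$ be the image. By \eqref{eq:inv} and by \eqref{eq:rec} for $\tilde u'$,
\begin{equation}\label{eq:im}
c(u'_v)\theta_0+\sum_{w\ne v}\langle u'_w,\kappa_0\rangle_w\in I(u)_R .
\end{equation}
Take $u'$ supported at $v$ and let $\bx$ vary. This gives $I(u')\subset I(u)$ for all $u'\in H^\mp$. By Lemma \ref{l:basis}, we can choose such a $u'$ with $q(u')$ a unit. Thus \eqref{eq:im} holds for families of both signs, with the same module $I(u)$ on the right.

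Let $Q=\overline M'/I(u)$. Let $w$ be a prime that splits completely in $k(\rho/J)$, and add it to $S'$. Taking $u'$ supported at $w$, we find that the image of $\kappa_0$ with coefficients in $Q$ pairs to zero with all of $H_w$. The Galois action at $w$ is trivial, so this image vanishes at $w$.

By Chebotarev's theorem, $\kappa(\bx)\in H^1(k,\rho\otimes Q)$ therefore vanishes over $k(\rho/J)$. It vanishes over $k$ as well, because $-1\in\rho(\Gal_k)$. This holds for every $\bx$ of type $L$, so $Q=0$ by Lemma \ref{l:nonzero}.
\end{proof}

\subsection{Injectivity}

\begin{proposition}\label{p:inj}
The map $c(u):M\to M'$ is bijective.
\end{proposition}

\begin{proof}
It suffices to show that $\overline M$ is no longer than $\overline M'$. Choose $\ell\notin S$ with $T_\ell,\ q_\ell+1\in J$. Change the invariants of $B'$ and $B$ at $\ell$ and at the distinguished real place. This gives a definite algebra $B_1$ and an indefinite algebra $B_1'$. Take the units of the maximal order as level at $\ell$, and let $M_1$ and $M_1'$ be the resulting modules.

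Use the Hecke algebra away from $S\cup\{\ell\}$, which surjects onto $T$, and let $\fa'$ be the preimage of $\fa$. Write $\lambda(\cdot)$ for the length modulo $\fa'$. We prove
\[
2\lambda(M)\le\lambda(M_1')\le\lambda(M_1)\le2\lambda(M').
\]
The middle inequality is Proposition \ref{p:surj} for the pair $(B_1,B_1')$.

For the other two we work at a large finite level at $v$, localize at $\fm$, and use the description of the special fibres at $\ell$ in \cite{Rib,Raj}. Let $w_\ell$ be the Atkin--Lehner involution, and let $\phi$ be the product of $w_\ell$ with a lift of Frobenius. Since $\brho(\Frob_\ell)$ has eigenvalues $1$ and $-1$, a module $\rho\otimes N$ is the sum of two generalized eigenspaces for $\phi$, each isomorphic to $N$.

\emph{First inequality.} The curve for $B_1'$ has totally degenerate reduction at $\ell$. Its Tate module is an extension of $H_1$ of the dual graph by $H^1$ of the dual graph twisted by $1$. On these two pieces $\phi$ acts by $\delta$ and by $\delta q_\ell\equiv-\delta$, for a sign $\delta$. So $M'_1$ is isomorphic to $H^1$ of the graph.

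The latter is the cokernel of the pullback $M^2\to M(\ell)$, where $M(\ell)$ is the module for $B$ with Iwahori level at $\ell$. The pushforward $M(\ell)\to M^2$ is onto, because its cokernel is $H_0$ of the graph, which is Eisenstein. The composite of the two maps has entries $q_\ell+1$ and $T_\ell$. Hence $M_1'$ surjects onto $(M/JM)^2$.

\emph{Last inequality.} Let $X(\ell)$ be the curve for $B'$ with Iwahori level at $\ell$. Its special fibre consists of two copies of the reduction of $X$, exchanged by $w_\ell$ and meeting along the Shimura set of $B_1$. Take cohomology with coefficients $\QQ_p/\ZZ_p$. The component group is Eisenstein, so there is an exact sequence
\[
0\to M_1^\vee\to H^1(X(\ell))^{I_\ell}\to H^1(X)^2\to0 .
\]
The operator $\phi$ acts on $M_1^\vee$ by a sign $\delta$.

Since $\rho/J$ is unramified at $\ell$, the module $H^1(X(\ell))[\fa']$ lies in the inertia invariants. Its two $\phi$-eigenspaces have the same length. The one for $\delta$ contains $M_1^\vee[\fa']$. The one for $-\delta$ injects into a $\phi$-eigenspace of $H^1(X)^2[\fa']$, which has length $2\lambda(M')$.
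\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{t:fin}, Proposition \ref{p:inj} and Lemma \ref{l:crit}, it remains to check \eqref{eq:rel}. Take $u'\in H^\mp$ orthogonal to $u$, viewed as a family supported at $v$, and put
\[
g=\Psi(\tilde u_\ell)^{-1}\Psi(\tilde u'_\ell)\in M_2(R).
\]
By reciprocity, the inner products of $\tilde u_\ell$ and $\tilde u'_\ell$ are the negatives of those of $u$ and $u'$. Since $\det\Psi$ is a unit times $q$, the matrix $g$ has trace $0$ and determinant $q(u')/q(u)$. Thus $g^2=-q(u')/q(u)$.

By \eqref{eq:rec} and \eqref{eq:inv}, we have $c(u)^{-1}c(u')\theta=\theta g$. So \eqref{eq:rel} holds on $\theta_0$. It therefore holds on $\overline M$ for every $\fa$, and hence on $M$.
\end{proof}

\section{Locally algebraic vectors}\label{s:alg}

Let $E/\QQ_p$ be large. The root vector $e_\tau$ maps $P'_{(x,\eta)}$ to $P'_{(x,\eta\alpha_\tau)}$. Multiplying $\eta$ by $\alpha_\tau$ raises the $\tau$-weights of $V_y$ by one and lowers its $\bar\tau$-weights by one. For $n\geq1$ consider the map
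\[
\lambda_{\tau,n}:H_y\longrightarrow\mathcal H_{\tau,n}(y):=H^1\bigl(L,V_y\otimes_{\tau,L}B_\dR^+/t^n\bigr).
\]
The target is nonzero exactly when $V_y$ has a $\tau$-Sen weight in $\{1-n,\dots,0\}$. If $V_y$ is de Rham, its dimension is the number of such weights. For $\phi\in P'_y$, let $c(\phi)\subset H_y$ denote the set $(1\otimes\phi)c(M)$.

\begin{lemma}\label{l:sen}
Suppose that $\dim\mathcal H_{\tau,n}(y_0)=1$. If $\phi\in P'_{y_0}$ and $e_\tau^n\phi=0$, then $\lambda_{\tau,n}(c(\phi))=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: locally algebraic vectors.} Let $\psi\in P'_y$ be locally algebraic, for any $y$. It factors through $H_1(X_{n'},\mathcal V^\vee)\otimes V$ for some level $n'$, where $V$ is an algebraic representation with associated local system $\mathcal V$.

The Kummer class of a divisor supported on a finite set $\Sigma$ is its boundary in the relative homology sequence of $(X_{n'},\Sigma)$. So over $L_{n'}$, the extension attached to $(1\otimes\psi)c(\mathbf y)$, for $\mathbf y\in Y$, is a subquotient of
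\[
H_1(X_{n'},\Sigma;\mathcal V^\vee)\otimes(V\circ\chi).
\]
The local system $\mathcal V$ is de Rham \cite{LZ}, and the cohomology of a smooth variety with de Rham coefficients is de Rham \cite{DLLZ}. Hence $c(\psi)$ dies in $H^1(L,V_y\otimes B_\dR)$. By \cite[Lemma 3.8.1]{BK} it dies in $H^1(L,V_y\otimes B^+_\dR)$, and so $\lambda_{\tau,n}(c(\psi))=0$.

If moreover $\psi\neq0$ and $e_\tau^n\psi=0$, then $\psi$ has weight $w$ in $\mathrm{Sym}^{2k}$ with $k-n<w\le k$. Then $V_y$ has the $\tau$-weight $w-k$, so $\mathcal H_{\tau,n}(y)\ne0$.

\emph{Step 2: interpolation.} By Tate--Sen theory in families \cite{BC,Bel}, the spaces $\mathcal H_{\tau,n}(y)$ are the fibres of a coherent sheaf $\mathcal H$ on $\mathfrak Y$. Locally it is the cokernel of $\gamma-1$ on a vector bundle, for $\gamma$ in the cyclotomic Galois group. The maps $\lambda_{\tau,n}$ come from a map $H\to\mathcal H(\mathfrak Y)$.

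Let $\mathfrak Z$ be the reduced support of $\mathcal H$. Near $y_0$ the sheaf $\mathcal H$ is cyclic, so $\mathcal H|_{\mathfrak Z}$ is free of rank one there. As $\mathfrak Y$ is Stein, there is a global map $\mathcal H\to\cO_{\mathfrak Z}$ that is nonzero on the fibre at $y_0$. Let $(h_i)$ be a basis of $H$, and lift the images of the $h_i$ to functions $f_i\in\cO(\mathfrak Y)$.

Given $\mu\in M$, write $c(\mu)=\sum h_i\otimes\mu_i$ and put $\mu^\sharp=\sum f_i\mu_i\in M'^{\rm an}$. By Step 1, $\mu^\sharp$ is killed by every locally algebraic vector in $\ker e_\tau^n$. We must show that $\phi(\mu^\sharp)=0$.

\emph{Step 3: density.} By Theorem \ref{t:fin}, $\phi$ is locally analytic. It is therefore enough to know that the locally algebraic vectors are dense in $\ker e_\tau^n$. Since $M'$ is free over $\ZZ_p[[K]]$, this is a local question about analytic functions on $\prod_\sigma\PGL_2$.

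Use coordinates on a translate of the big cell in which $e_\tau$ is a coordinate vector field. A germ killed by $e_\tau^n$ is then a limit of polynomials killed by $e_\tau^n$. These polynomials are regular functions on the group divided by powers of one regular function $\Delta$, with $e_\tau\Delta=0$ and $\Delta=1$ at the given point. Near that point, $\Delta^{-1}$ is a limit of polynomials in $\Delta$. This proves the density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Fix $\tau$. The $\tau$-weights of $V_y$ are $w-k$ and $w+k+1$, with $|w|\le k$. Put $n=n_\tau=k+1-w$ and $y'=(x,\eta\alpha_\tau^n)$. The Casimir element acts by $k(k+1)$. So the maps
\[
e=e_\tau^n:P'_y\to P'_{y'},\qquad f=e_{\bar\tau}^n:P'_{y'}\to P'_y
\]
satisfy $fe=0$ and $ef=0$. For the same reason, $\phi\in P'_y$ is locally algebraic if and only if $e_\tau^{n_\tau}\phi=0$ for all $\tau$.

The $\bar\tau$-weights of $V_{y'}$ are $-2k-1$ and $0$, and $n\le2k+1$. So both $\mathcal H_{\tau,n}(y)$ and $\mathcal H_{\bar\tau,n}(y')$ are lines.

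The representations $V_y$ and $V_{y'}$ have the same Weil--Deligne representation, and each is conjugate to its Tate dual. So for both of them $H^1_f=H^1_g$ is a Lagrangian of dimension $2d$. It is the kernel of the map to $H^1(L,V\otimes B_\dR^+)$, whose target has dimension $2d$ \cite{BK}. This map is therefore onto. Hence $\lambda_{\tau,n}$ at $y$ and $\lambda_{\bar\tau,n}$ at $y'$ are given by pairing with nonzero vectors $a_\tau\in H_y$ and $a'\in H_{y'}$. Moreover, the $a_\tau$ span $H^1_f(L,V_y)$.

Let $r=\dim P'_y$ and $r'=\dim P'_{y'}$. By Lemma \ref{l:sen}, $\ker e\subset\ker c(a_\tau)$ and $\ker f\subset\ker c(a')$. By Theorem \ref{A} and (S1), the larger kernels have dimension at most $r/2$ and $r'/2$. Since $fe=0$,
\[
r/2\le\dim\im e\le\dim\ker f\le r'/2 .
\]
Using $ef=0$ in the same way gives $r'\le r$. So all these inequalities are equalities, and $\ker e_\tau^{n_\tau}=\ker c(a_\tau)$. Intersecting over all $\tau$ proves the theorem.
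\end{proof}

\section{Multiplicities and homological branching}\label{s:mult}

\subsection{The generic multiplicity}

\begin{proof}[Proof of Theorem \ref{C}{\rm(i)}]
By Theorem \ref{A}, $M\simeq M'$ as $A$-modules, so $T$ acts faithfully on each. One of the two groups is $\PGL_2(F)$. For that group, the $x$ occurring in the smooth vectors are Zariski dense. By \eqref{eq:TS}, each of them admits all but finitely many $\eta$ of finite order, because $\pi^D$ is finite-dimensional. Hence $M$ and $M'$ are supported on all of $\Spec A$.

Smooth vectors are dense in the duals of both modules. So the points at which $P'_y$ contains a nonzero smooth vector are Zariski dense, and so are the points at which $P_y$ does. All these points are balanced.

After an unramified extension of scalars, $H$ is split and we have \eqref{eq:morita}. Let $\mathcal U$ be a dense open subset of a component on which the fibres of $W_0$ and $W_1$ have constant dimensions $w_0$ and $w_1$. By Theorem \ref{B} and (S2), at a balanced point of $\mathcal U$ the locally algebraic part of $P'_y$ has dimension $w_0$ or $w_1$.

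By \eqref{eq:TS}, this dimension is $m(x)>0$ at a point of the first kind, and $0$ at a point of the second kind. Therefore $\{w_0,w_1\}=\{m(x),0\}$.
\end{proof}

\subsection{Freeness}

We return to the notation of \S\ref{s:adm}. Put $\mathsf N=\sM/(\varpi,t)\sM$. By Proposition \ref{p:nilp}, its graded module for the weight filtration is finite over $k_E[b]$.

\begin{lemma}\label{l:depth}
If $\mathsf N$ has projective dimension at most $2d$ over $k_E[[K]]$, then it is free over $k_E[[\Gamma\cap K]]$.
\end{lemma}

\begin{proof}
By Poincar\'e duality, $H^i(K^{p^n},\mathsf N)=0$ for $i<d$ and all $n$. We claim that restriction
\[
\varinjlim_nH^i(K^{p^n},\mathsf N)\longrightarrow\varinjlim_nH^i((\Gamma\cap K)^{p^n},\mathsf N)
\]
is bijective. The right side is the local cohomology of $\mathsf N$ over $k_E[[b]]$. So the claim shows that $\mathsf N$ has depth $d$, and it is then free.

Compute both sides with the filtered bar resolutions, using cochains of bounded filtration degree. The associated graded complexes compute
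\[
\Ext^i_{k_E[b,x]}\bigl(k_E[b,x]/(b^{p^n},x^{p^n}),\gr\mathsf N\bigr)\quad\text{and}\quad\Ext^i_{k_E[b]}\bigl(k_E[b]/(b^{p^n}),\gr\mathsf N\bigr).
\]
Their limits over $n$ are the local cohomology groups of $\gr\mathsf N$ with respect to $(b,x)$ and to $(b)$. These agree, since $\gr\mathsf N$ is finite over $k_E[b]$.

Local cohomology vanishes in degrees above some constant $\delta$. So the same is true of all these $\Ext$ groups, uniformly in $n$. By completeness, the subcomplexes $\mathrm{Fil}^{>\delta}$ are acyclic, and we may divide by them. On the quotients the filtration is exhaustive and terminates at $\delta$. There a graded quasi-isomorphism is a quasi-isomorphism, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}{\rm(ii)}]
Suppose that $M$ has a smooth patching; the other case is identical. The module $M_\infty$ is Cohen--Macaulay over $R_\infty[[K]]$ of grade $2d$. Its fibre $M/\fm M$ has dimension at most $d$ by Proposition \ref{p:nilp}, hence grade at least $2d$ over $\FF[[K]]$. The miracle flatness theorem \cite[Cor.~A.29, Prop.~A.30]{GN} says that in this situation $M_\infty$ is flat over $R_\infty$.

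The Koszul complex of a regular system of parameters of $R_\infty$ is thus a free resolution of $M/\fm M$ over $S_\infty[[K]]$, of length $\dim S_\infty+2d$. So $M/\fm M$ has projective dimension at most $2d$ over $\FF[[K]]$.

Write $\Gamma=\Delta\times\ZZ_p^d$, with $\Delta$ cyclic of order prime to $p$. By Lemma \ref{l:depth}, $M/\fm M$ has depth $d$ over $\FF[[\ZZ_p^d]]$, so it is free over this ring. By flatness, $M_\infty$ is free over $R_\infty[[\ZZ_p^d]]$. Hence $R_\infty/(z)=T$, and $M$ is projective over $A$.

It follows that $W_0$ and $W_1$ in \eqref{eq:morita} are projective. By (i), on each connected component of $\Spec A$ one of them is zero and the other has some rank $m$. The components are indexed by the characters of $\Delta$, and these are the powers of $\alpha_\tau|_\Delta$.

For general $y$, the operator $e_{\bar\tau}e_\tau$ is a nonzero scalar on $P'_y$, so $e_\tau:P'_{(x,\eta)}\to P'_{(x,\eta\alpha_\tau)}$ is injective. Hence $m$ is the same on all components. Thus $M$ and $M'$ are free of rank $2^{2d-1}m$, and their fibres are as stated.

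Finally, let $x$ be classical, and choose $\eta$ occurring in the locally algebraic vectors of $\Pi'_x$. Theorem \ref{B}, (S2) and \eqref{eq:TS} give $m(x)=m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The dual of $\Pi$ is free of rank $r$ over the Iwasawa algebra of $\Gamma$ with coefficients in $E$. This also holds at the points of $R_\infty$, by the proof above. So $\Pi|_\Gamma\simeq\mathcal C(\Gamma,E)^{\oplus r}$ is injective, which gives the first formula.

For the second, resolve the dual of $\eta$ by the Koszul complex for $\ZZ_p^d\subset\Gamma$. Its $\Ext$ groups into a free module of rank one vanish outside degree $d$, and in degree $d$ they have dimension one.
\end{proof}

\end{document}
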